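\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
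\newcommand{\bC}{{\bm C}}
\newcommand{\bcC}{{\bm{\mathcal C}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}

\title{Mixed Poincar\'e polynomials of generic\\ $\GL_n$- and $\PGL_n$-character stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Letellier and Scognamiglio conjectured a formula for the mixed Poincar\'e polynomials of generic $\PGL_n$-character stacks with coefficients in local systems, and proved its Euler specialization. We prove their conjecture in every rank and genus and for all generic conjugacy classes. We deduce it from the corresponding equivariant formula for $\GL_n$, which we also prove. That formula contains the conjectures of Hausel--Rodriguez-Villegas, of Hausel--Letellier--Rodriguez-Villegas and of Letellier on mixed Hodge polynomials of character varieties. The main new step is a count of parabolic bundles with a nilpotent endomorphism and a section. It computes the cohomology of the Hilbert schemes of spectral curves, and hence, by the $P=W$ theorem, the weight filtration.
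\end{abstract}

\tableofcontents

\section{Introduction}

Consider a compact Riemann surface of genus $g\geq0$ with $k\geq1$ punctures. Its character varieties parametrize local systems whose monodromy at each puncture lies in the closure of a given conjugacy class. We study the weight filtration on their intersection cohomology when the classes are generic.

For $\GL_n$, Hausel and Rodriguez-Villegas \cite[Conjecture 4.2.1]{HRV} proposed a formula for the mixed Hodge polynomial in the case of one puncture with central monodromy. Hausel, Letellier and Rodriguez-Villegas \cite[Conjecture 1.2.1]{HLRV} extended it to semisimple classes by means of Macdonald polynomials, and Letellier \cite[Conjecture 4.5]{L} extended it to arbitrary classes. These formulas involve a variable $q$ for the weight and a variable $t$ for the degree. The same papers establish them at $t=-1$. At $q=1$ they were proved by Schiffmann \cite{Sch}, Mellit \cite{Mel} and Ballandras \cite{Bal}. Recently Schiffmann and Vasserot \cite{SV} determined the pure part in the case of central monodromy.

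For $\PGL_n$, centralizers may be disconnected, so conjugacy classes can carry non-trivial equivariant local systems. Letellier and Scognamiglio \cite[Conjecture 1.1.1]{LS} conjectured a formula for the intersection cohomology with these coefficients. They proved it at $t=-1$, and for regular semisimple classes when $(g,n,k)=(0,2,4)$. They also reduced it to a twisted form of the conjecture for $\GL_n$.

We prove all these conjectures as identities in both variables. We state the results over $\C$, and treat positive characteristic in \S\ref{s:charp}.

\subsection{Twisted mixed Poincar\'e polynomials for $\GL_n$}

A $k$-tuple $\bC=(C_1,\dots,C_k)$ of conjugacy classes of $\GL_n$ is \emph{generic} if $\prod_i\det C_i=1$ and if, for $0<r<n$, no product obtained by choosing $r$ of the $n$ eigenvalues of each $C_i$ equals $1$. Put
\[
\cM_{\overline\bC}=\Big\{(A_j,B_j,X_i)\in\GL_n^{2g}\times\prod_i\overline C_i\ \Big|\ \prod_{j=1}^g[A_j,B_j]\,X_1\cdots X_k=1\Big\}\Big/\PGL_n .
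\]
If non-empty, this is an affine variety of dimension $d_\bC=(2g-2)n^2+2+\sum_i\dim C_i$. The finite group
\[
H(\bC)=\{y\in(\C^\times)^k\mid y_iC_i=C_i\text{ for all }i,\ \ y_1\cdots y_k=1\}
\]
acts on it by $X_i\mapsto y_iX_i$. For $y\in H(\bC)$ put
\[
IH_c^y(\cM_{\overline\bC};q,t)=\sum_{i,j}\Tr\big(y\mid\Gr^W_iIH^j_c(\cM_{\overline\bC})\big)\,q^{i/2}t^j .
\]
The rational function $\HH_{\bC,y}(z,w)$ below is defined in \S\ref{s:H}. It is written $\HH_{g,\bm\omega_{o(y)}}(z,w)$ in \cite{LS}.

\begin{theorem}\label{thmA}
Let $\bC$ be generic. The mixed Hodge structure on $IH_c^\bullet(\cM_{\overline\bC})$ is of Hodge--Tate type, and for every $y\in H(\bC)$,
\[
IH_c^y(\cM_{\overline\bC};q,t)=(qt^2)^{d_\bC/2}\,\HH_{\bC,y}\Big(-t\sqrt q,\frac1{\sqrt q}\Big).
\]
\end{theorem}

This is the twisted conjecture of \cite[\S4.3]{LS}, in any genus. For $y=1$ it is the conjecture of \cite{L}, which contains those of \cite{HLRV} and \cite{HRV}.

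\subsection{Local systems on $\PGL_n$-character stacks}\label{s:introPGL}

Let $\bcC=(\cC_1,\dots,\cC_k)$ be conjugacy classes of $\PGL_n$, and choose classes $C_i\subset\GL_n$ above them. The tuple $\bcC$ is \emph{generic} if $\bC(\nu)=(C_1,\dots,C_{k-1},\nu^{-1}C_k)$ is generic for each of the $n$ solutions of $\nu^n=\prod_i\det C_i$. The quotient stack $\cM_{\overline\bcC}$ is defined by the same equation as above, inside $\PGL_n^{2g}\times\prod_i\overline\cC_i$.

The map $\prod_iC_i\to\prod_i\cC_i$ is a Galois covering with group
\[
A(\bcC)=\{y\in(\C^\times)^k\mid y_iC_i=C_i\text{ for all }i\}.
\]
A character $\chi$ of this group therefore gives a local system $\cE_\chi$ on the open substack $\cM_\bcC$ where $X_i\in\cC_i$ for all $i$.

\begin{theorem}\label{thmB}
For every generic $\bcC$ and every character $\chi$ of $A(\bcC)$,
\[
IH_c(\cM_{\overline\bcC},\cE_\chi;q,t)=\frac{n\,(qt^2)^{d_\bC/2}}{|A(\bcC)|\,(qt^2+t)^{2g}}\sum_{y\in H(\bC)}\chi(y)\,\HH_{\bC,y}\Big(-t\sqrt q,\frac1{\sqrt q}\Big).
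\]
\end{theorem}

To recover the form in which \cite[Conjecture 1.1.1]{LS} is stated, collect the $y$ according to the tuple $r$ of orders of their coordinates. By \cite[\S5.5.2]{LS}, the sum of $\chi(y)$ over those with a given $r$ is $\iota(\bcC)\Delta_r^{s_\chi}/n$, in the notation of that paper.

\subsection{The pure part and Langlands duality}

Write $PIH_c(-;q)=\sum_j\dim\Gr^W_jIH_c^j(-)\,q^{j/2}$ for the pure part.

\begin{cor}\label{corC}
For generic $\bC$ we have $PIH_c(\cM_{\overline\bC};q)=q^{d_\bC/2}\,\HH_{\bC,1}(0,\sqrt q)$. For generic $\bcC$ and $g=0$ we have
\[
PIH_c(\cM_{\overline\bcC},\cE_\chi;q)=q^{d_\bC/2}\cdot\frac{n}{|A(\bcC)|}\sum_{y\in H(\bC)}\chi(y)\,\HH_{\bC,y}(0,\sqrt q).
\]
\end{cor}

For semisimple $\bC$, the polynomial $\HH_{\bC,1}(0,\sqrt q)$ is the Kac polynomial of a comet-shaped quiver \cite{HLRV2}. The first formula is thus the purity conjecture with punctures, which is left open in \cite{SV}. By \cite[\S8.2]{LS}, the right-hand side of the second formula is $q^{d_\bC/2}$ times the multiplicity of the trivial character in a product of characteristic functions of character-sheaves on $\SL_n$. So the interpolation proposed in \cite{LS}, between convolution on $\PGL_n(\F_q)$ and multiplication on $\SL_n(\F_q)$, holds unconditionally.

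\subsection{Comments on the proof}

Chuang, Diaconescu and Pan \cite{CDP}, and Chuang, Diaconescu, Donagi and Pantev \cite{CDDP}, derived the conjectures for $\GL_n$ in string theory from the refined stable pair theory of a threefold. Our strategy is guided by theirs, but we use no Donaldson--Thomas theory.

By the $P=W$ theorem \cite{MS,HMMS}, we have to compute the perverse filtration of a Hitchin system. If the residues of the Higgs field are generic, all spectral curves are integral. The formula of Maulik--Yun \cite{MY} and Migliorini--Shende \cite{MiS} then expresses this filtration through the relative Hilbert schemes of the spectral curves. These have pure cohomology, so it suffices to count their points. As in the work of Crawley-Boevey and Van den Bergh on quivers \cite{CBVdB}, and its equivariant version \cite{HLRV3}, this becomes a count of indecomposable objects. Here they are parabolic bundles, weighted by their number of sections.

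Following Schiffmann \cite{Sch} and Mellit \cite{Mel}, we replace indecomposable bundles by bundles with a nilpotent endomorphism. The new observation is Lemma \ref{l:rec}. In the presence of a section, Serre duality gives a recursion which turns the count into a sum of Euler products indexed by partitions. The idea of identifying local factors by a computation on $\mathbb P^1$ is taken from \cite{Mel}, although our local factors are different. The return to character varieties uses a variant of Mellit's cell decomposition \cite{MelCell}, and Springer theory as in \cite{L}. The passage to $\PGL_n$ is that of \cite{LS}.

\subsection{Structure of the paper}

Section \ref{sec:sym} collects facts on symmetric functions. Sections \ref{sec:count} and \ref{sec:hilb} contain the counts over finite fields. Section \ref{sec:perv} computes the perverse filtration with its Weyl group action. Theorem \ref{thmA} is proved in Section \ref{sec:GL}, and Theorem \ref{thmB} and Corollary \ref{corC} in Section \ref{sec:PGL}. Section \ref{sec:ex} gives an example.

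\section{Preliminaries on symmetric functions}\label{sec:sym}

\subsection{The functions $\HH_{\bC,y}$}\label{s:H}

We use the notation of \cite{Mac}. A box of a partition $\lambda$ has arm length $a$, leg length $l$ and hook length $h=a+l+1$, and $n(\lambda)=\sum_i(i-1)\lambda_i$ is the sum of the leg lengths. Let $\langle\,,\rangle$ be the Hall pairing and $\varepsilon$ the involution $s_\lambda\mapsto s_{\lambda'}$, both extended to $k$ sets of variables $\x_1,\dots,\x_k$. Put $\fS=S_n^k$. For $\sigma\in\fS$, let $p_\sigma$ be the product of the power sums $p_\rho(\x_i)$, where $\rho$ runs over the cycle lengths of $\sigma_i$ and $1\le i\le k$. Then $\varepsilon p_\sigma=\sgn(\sigma)p_\sigma$.

Let $\psi_r$ raise all variables to the $r$-th power, let $\Exp f=\exp\sum_{r\geq1}\psi_r(f)/r$, and let $\Log$ be the inverse of $\Exp$. With $\widetilde H_\lambda$ the modified Macdonald polynomials, put
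\[
\Omega=\sum_\lambda\mathcal H_\lambda(z,w)\prod_{i=1}^k\widetilde H_\lambda(\x_i;z^2,w^2),\qquad
\mathcal H_\lambda=\prod_{s\in\lambda}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}.
\]
As in \cite{HLRV,L}, let $\HH_n(z,w)$ be the part of $(z^2-1)(1-w^2)\Log\Omega$ of degree $n$ in each $\x_i$. It satisfies $\HH_n(z,w)=\HH_n(w,z)=\HH_n(-z,-w)$.

Let $C\subset\GL_n$ be a class with Jordan type $\lambda^c$ at the eigenvalue $c$. If $yC=C$ and $y\in\C^\times$ has order $r$, put $s_{C,y}=\prod_c\psi_r(s_{\lambda^c})$, where $c$ runs over the eigenvalues modulo multiplication by $y$. We define
\[
s_{\bC,y}=\prod_is_{C_i,y_i}(\x_i),\qquad \HH_{\bC,y}(z,w)=\langle\HH_n(z,w),\varepsilon s_{\bC,y}\rangle .
\]

\begin{remark}\label{r:k3}
Adding a puncture with class $\{1\}$ does not change $\cM_{\overline\bC}$. It does not change $\HH_{\bC,y}$ either, because $\varepsilon s_{(1^n)}=h_n$ and $\widetilde H_\lambda(1,0,\dots)=1$. So we may assume $k\geq3$ when proving Theorem \ref{thmA}.
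\end{remark}

\subsection{A change of parameters}

Let $u$ be an indeterminate, and let $q$ be an indeterminate or a prime power. In the second case we apply $\psi_r$ before specializing $q$. Put
\[
H_\lambda(\x)=\widetilde H_\lambda(\x;qu,u^{-1}),\qquad\zeta_0(u)=\frac1{(1-u)(1-qu)},\qquad\mathcal K=\Exp\big(\zeta_0(u)p_1(\x)p_1(\y)\big).
\]

\begin{lemma}\label{l:mac}
The $H_\lambda$ form a basis of the symmetric functions over $\Q(q)((u))$, and:
\begin{enumerate}
\item[(i)] $u^{n(\lambda)}H_\lambda=s_\lambda+O(u)$, and $H_\lambda(1,0,\dots)=1$.
\item[(ii)] $\mathcal K=\sum_\lambda u^{2n(\lambda)}\prod_{s\in\lambda}\zeta_0(q^au^h)\,H_\lambda(\x)H_\lambda(\y)$.
\item[(iii)] There is an operator $\Delta$ on symmetric functions in $\x$, diagonal in the basis $H_\lambda$ with distinct eigenvalues, such that
$\Delta\mathcal K=\mathcal K\cdot\zeta_0(u)\sum_{r\geq1}u^{1-r}e_r(\x)e_r(\y)$.
\end{enumerate}
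\end{lemma}

\begin{proof}
We have $u^{n(\lambda)}H_\lambda=\sum_\mu K_{\mu\lambda}(qu,u)s_\mu$, where the Kostka--Macdonald coefficients are polynomials with $K_{\mu\lambda}(0,0)=\delta_{\mu\lambda}$ \cite{Mac,Hai}. This gives the first assertion and (i).

Put $q_1=qu$, $q_2=u^{-1}$ and $\kappa=(1-q_1)(1-q_2)$, so that $\kappa\zeta_0(u)=-u^{-1}$. We use two identities from \cite[\S1]{GHT}, in plethystic notation. The first is
\[
e_r[XY/\kappa]=\sum_{|\lambda|=r}\frac{H_\lambda[X]H_\lambda[Y]}{\prod_{s\in\lambda}(q_1^a-q_2^{l+1})(q_2^l-q_1^{a+1})}.
\]
Dividing it by $(-u)^r$ gives (ii). The second says that the operator
\[
\mathsf Df=\text{constant term in $z$ of } f[X+\kappa/z]\Exp[-zX]
\]
satisfies $\mathsf DH_\lambda=(1-\kappa B_\lambda)H_\lambda$, with $B_\lambda=\sum_{(i,j)\in\lambda}q_1^{j-1}q_2^{i-1}=\sum_{(i,j)\in\lambda}q^{j-1}u^{j-i}$. The $B_\lambda$ are distinct, since they determine the lengths of the diagonals of $\lambda$. Finally $\mathsf D\mathcal K/\mathcal K$ is the constant term of $\Exp[-Y/(uz)]\Exp[-zX]$, which is $\sum_{r\geq0}u^{-r}e_r(\x)e_r(\y)$. So $\Delta=(1-\mathsf D)/\kappa$ satisfies (iii).
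\end{proof}

For indeterminates $q$ and $\alpha=(\alpha_1,\dots,\alpha_{2g})$, put $\zeta(u)=\zeta_0(u)\prod_j(1-\alpha_ju)$ and
\begin{equation}\label{e:Psi}
\Psi(q,\alpha;u)=\sum_\lambda u^{(2-2g)n(\lambda)}\prod_{s\in\lambda}\zeta(q^au^h)\prod_{i=1}^kH_\lambda(\x_i).
\end{equation}
Let $\Phi_n(q,\alpha;u)$ be the part of $\Log\Psi$ of degree $n$ in each $\x_i$. Its coefficients lie in $\Q[q,\alpha]((u))$.

\begin{lemma}\label{l:spec}
We have
\[
\Phi_n(v^2,v,\dots,v;u)=\frac{u^{n(g-1)+1}}{(1-u)(1-v^2u)}\,\HH_n\Big(v\sqrt u,\frac1{\sqrt u}\Big).
\]
\end{lemma}

\begin{proof}
Put $z=v\sqrt u$ and $w=1/\sqrt u$. The substitution commutes with the $\psi_r$ and sends $q^au^h$ to $z^{2a}w^{-2l-2}$. Hence $\zeta(q^au^h)$ becomes $u^{(g-1)(2l+1)}$ times the factor of $\mathcal H_\lambda$ attached to the same box. The coefficient of $\prod_iH_\lambda(\x_i)$ in \eqref{e:Psi} becomes $u^{(g-1)|\lambda|}\mathcal H_\lambda$. We conclude by $(z^2-1)(1-w^2)=(1-u)(1-v^2u)/u$.
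\end{proof}

\section{Parabolic bundles with a section}\label{sec:count}

In this section and the next, $q$ is a prime power and $\Sigma$ is a smooth projective geometrically connected curve of genus $g$ over $\F_q$. We fix distinct rational points $p_1,\dots,p_k$ and put $D=\sum p_i$. We specialize $\alpha$ so that $\zeta(u)$ is the zeta function of $\Sigma$.

\subsection{Generating series}

Fix $n$, and an integer $m\geq\max(n,2)$ prime to $q$. A \emph{parabolic bundle} $E$ is a vector bundle on the stack of $m$-th roots of $\Sigma$ along $D$. Let $\fp_i$ be the point of this stack with $m\fp_i=p_i$, and put $\fp=\sum\fp_i$. The \emph{underlying bundle} of $E$ is its direct image on $\Sigma$. We write $\deg E$ and $h^0(E)$ for the degree and the dimension of the space of sections of the underlying bundle.

At $p_i$, the direct images of the $E(-j\fp)$ give lattices $E^j\supset E^{j+1}$, $j\in\Z$, with $E^{j+m}=\varpi E^j$ for a uniformizer $\varpi$. In this way a parabolic bundle is the same as a bundle on $\Sigma$ with an $m$-step flag, repetitions allowed, at each $p_i$. Put
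\[
\x^E=\prod_{i=1}^k\prod_{j=1}^mx_{i,j}^{\dim(E^{j-1}/E^j)_{p_i}}.
\]
Serre duality reads $\Ext^1(E,E')^*=\Hom(E',E\otimes\omega)$, where $\omega=K_\Sigma(D)(-\fp)$.

Fix $N\geq n(2g+k)$. We call $E$ \emph{admissible} if its underlying bundle has no quotient bundle of slope less than $-N$. This property is stable under extensions and quotients, and is unaffected by extension of the ground field. In a given rank, the degrees of admissible bundles are bounded below and there are finitely many in each degree. So the sums below are Laurent series in $u$.

\emph{All series are taken modulo terms of degree greater than $n$ in $\x_1$.} As $m\ge n$, we may identify symmetric polynomials in $m$ variables with symmetric functions.

For $b\in\{0,1\}$ put $\wt_b(E)=q^{b\,h^0(E)}u^{\deg E}\x^E$. A \emph{pair} is a parabolic bundle with a nilpotent endomorphism $\theta$. For $e\geq1$ define
\[
I^b_e=\sum_E\wt_b(E)^e,\qquad\Theta^b_e=\sum_{(E,\theta)}\frac{\wt_b(E)^e}{|\Aut(E,\theta)|},\qquad F_e=\frac{I_e^1-I_e^0}{q^e-1}.
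\]
Both sums run over isomorphism classes of admissible objects over $\F_{q^e}$. The first is over absolutely indecomposable parabolic bundles, and the second is over pairs. The aim of this section is the following result.

\begin{theorem}\label{t:count}
We have $\Theta^1_1/\Theta^0_1=\Psi(q,\alpha;u)$. The part of degree $n$ of $F_1$ is $\Phi_n(q,\alpha;u)$.
\end{theorem}

We start from a standard identity \cite{Sch,Mel}.

\begin{lemma}\label{l:log}
We have $\log\Theta^b_e=\sum_{j\geq1}I^b_{ej}\big/\big(j(q^{ej}-1)\big)$. In particular $\Theta_1^1/\Theta_1^0=\exp\sum_{e\geq1}F_e/e$.
\end{lemma}

\begin{proof}
We may take $e=1$. Let $E=\bigoplus E_i^{m_i}$, where the $E_i$ are distinct indecomposables and $\End E_i$ has residue field $\F_{Q_i}$. Reducing modulo the radical of $\End E$, the number of nilpotent endomorphisms divided by $|\Aut E|$ is $\prod_iQ_i^{m_i^2-m_i}/|\GL_{m_i}(\F_{Q_i})|$. The weight is multiplicative in direct sums, and Euler's identity gives
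\[
\sum_{r\geq0}\frac{Q^{r^2-r}}{|\GL_r(\F_Q)|}z^r=\exp\sum_{j\geq1}\frac{z^j}{j(Q^j-1)}.
\]
It remains to note that indecomposables with residue field $\F_{q^d}$ correspond to Frobenius orbits of size $d$ of indecomposables over $\overline\F_q$.
\end{proof}

\subsection{A recursion}

We write $\Hom_\theta$ and $\Ext^1_\theta$ for morphisms and extensions of pairs. For a pair $M$ over $\F_q$, put
\[
S(M)=\sum_{E\text{ admissible pair}}\frac{|\Hom_\theta(M,E)|}{|\Aut_\theta E|}\wt_0(E).
\]
Then $S(0)=\Theta_1^0$. For $M_0=\cO[\theta]/(\theta^n)$ we have $\Hom_\theta(M_0,E)=H^0(E)$ in rank at most $n$, so $S(M_0)=\Theta^1_1$.

\begin{lemma}\label{l:rec}
Let $M$ be a pair, and assume that every pair receiving a generically surjective morphism from $M$ is admissible. Then
\[
S(M)=\sum_{M\to M'}\wt_0(M')\,S(M'\otimes\omega^{-1}),
\]
where the sum is over isomorphism classes of pairs $M'$, possibly zero, equipped with a generically surjective morphism from $M$.
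\end{lemma}

\begin{proof}
Given $M\to E$, let $M'\subset E$ be the saturation of the image and let $E''=E/M'$. The object $(M\to M')$ has no non-trivial automorphism. As $M'$ is admissible, $E$ is admissible if and only if $E''$ is. For fixed $M'$ and $E''$, the extensions $0\to M'\to E\to E''\to0$, each counted with the inverse of its number of automorphisms, have total mass $|\Ext^1_\theta(E'',M')|/|\Hom_\theta(E'',M')|$.

Consider the exact sequence, in which all groups have arguments $(E'',M')$,
\[
0\to\Hom_\theta\to\Hom\xrightarrow{[\theta,\,\cdot\,]}\Hom\to\Ext^1_\theta\to\Ext^1\xrightarrow{[\theta,\,\cdot\,]}\Ext^1.
\]
It shows that the mass is the cardinality of the kernel of the last map, which is also that of its cokernel. By Serre duality this cokernel is dual to $\Hom_\theta(M'\otimes\omega^{-1},E'')$. Summing over $E''$ gives the formula.
\end{proof}

We apply the lemma repeatedly, starting from $M_0$. The pair $M_i$ obtained at the $i$-th step receives a generically surjective map from $(K_\Sigma(D)^{1-i})^{\oplus n}$. It is therefore admissible for $i\leq n+1$, and no further step is needed in rank at most $n$. We obtain
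\begin{equation}\label{e:chains}
Z:=\Theta^1_1/\Theta^0_1=\sum\wt_0(M_1)\cdots\wt_0(M_r),
\end{equation}
where the sum is over $r\geq0$ and over chains of non-zero pairs with generically surjective morphisms $M_0\to M_1$ and $M_i\to M_{i+1}\otimes\omega$ for $1\le i<r$.

\subsection{Euler products}

Put $L_i=M_i\otimes K_\Sigma(D)^{i-1}$, so that the morphisms become $M_0\to L_1$ and $L_i\to L_{i+1}(-\fp)$. They identify the generic fibre of $L_i$ with $\F_q(\Sigma)[\theta]/(\theta^{\lambda_i})$, for a partition $\lambda$, and they become the natural projections. A chain is therefore the same as a collection of lattices in these fixed spaces, chosen independently at the closed points of $\Sigma$.

Let $O=\F_q[[\varpi]]$ and $R_i=O[\theta]/(\theta^{\lambda_i})$, and let $\mathrm{pr}:R_i[\varpi^{-1}]\to R_{i+1}[\varpi^{-1}]$ be the projection. Define
\[
G_\lambda(q,u)=\sum u^{\sum_i\dim L_i/R_i},
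\]
summed over $\theta$-stable $O$-lattices $L_i\subset R_i[\varpi^{-1}]$ with $1\in L_1$ and $\mathrm{pr}(L_i)\subset L_{i+1}$. Define also
\[
G_\lambda(q,u;\x)=\sum u^{\sum_i\dim L_i^0/R_i}\prod_i\prod_{j=1}^mx_j^{\dim L_i^{j-1}/L_i^j},
\]
summed over decreasing sequences $(L_i^j)_{j\in\Z}$ of $\theta$-stable lattices in $R_i[\varpi^{-1}]$ such that
\[
L_i^{j+m}=\varpi L_i^j,\qquad1\in L_1^0,\qquad\mathrm{pr}(L_i^j)\subset L_{i+1}^{j+1}.
\]
These conditions imply $R_i\subset L_i^0$, so both sums are power series in $u$. The twist by $K_\Sigma(D)$ contributes $u^{-(2g-2+k)n(\lambda)}$ to \eqref{e:chains}. Hence
\begin{equation}\label{e:fact}
Z=\sum_\lambda a_\lambda(\Sigma)\prod_{i=1}^k\Pi_\lambda(\x_i),
\end{equation}
where, with $x$ running over all closed points of $\Sigma$,
\[
a_\lambda(\Sigma)=u^{(2-2g)n(\lambda)}\prod_xG_\lambda(q^{\deg x},u^{\deg x}),\qquad
\Pi_\lambda(\x)=u^{-n(\lambda)}\frac{G_\lambda(q,u;\x)}{G_\lambda(q,u)}.
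\]
Note that $a_\lambda(\Sigma)$ does not depend on $D$, and that $\Pi_\lambda$ does not depend on $(\Sigma,D)$. At this stage we only know that $\Pi_\lambda$ is a homogeneous polynomial of degree $|\lambda|$ in $x_1,\dots,x_m$.

\begin{lemma}\label{l:lead}
We have $u^{n(\lambda)}\Pi_\lambda=s_\lambda+O(u)$.
\end{lemma}

\begin{proof}
Clearly $G_\lambda(q,0)=1$. The constant term of $G_\lambda(q,u;\x)$ comes from the sequences with $L_i^0=R_i$ for all $i$. Then $L_i^j=\varpi R_i+\theta^{c_{i,j}}R_i$ for $0\le j\le m$, with $0=c_{i,0}\leq\dots\leq c_{i,m}=\lambda_i$. The remaining condition is $c_{i+1,j+1}\leq c_{i,j}$. It says that $c_{i,j}$ is the number of entries at most $j$ in row $i$ of a semistandard tableau of shape $\lambda$.
\end{proof}

\subsection{The projective line}

Write $Z_k$ for the series $Z$ of $\mathbb P^1$ marked at the first $k$ of the points $0,\infty,1$.

\begin{lemma}\label{l:P1}
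We have $Z_2(\x,\y)=\mathcal K$ and $Z_1(\x)=Z_2(\x,(1,0,\dots))$. The coefficient of $z$ in $Z_3(\x,\y,(1,z,0,\dots))$ is $\Delta\mathcal K$.
\end{lemma}

\begin{proof}
We use Lemma \ref{l:log} and classify indecomposables over $\overline\F_q$. With at most two marked points, every parabolic bundle is a sum of line bundles \cite{GL}. The first two claims follow, since $\sum_{c\geq0}\frac{q^{c+1}-1}{q-1}u^c=\zeta_0(u)$.

Only $F_1$ contributes to the term of $\log Z_3$ which is linear in $z$. This term counts indecomposable objects consisting of a parabolic bundle $L_1\oplus\dots\oplus L_r$ on $(\mathbb P^1,0,\infty)$ and a line in its fibre at $1$. If some coordinate of the line vanishes, a summand splits off. If $\Hom(L_i,L_j)\neq0$ with $i\neq j$, this space contains a monomial, which does not vanish at $1$, and an automorphism makes one coordinate vanish. Conversely, if all coordinates are non-zero and all these $\Hom$ spaces vanish, the only endomorphisms are scalars, and the isomorphism class does not depend on the line. So we have to count sets of $r$ line bundles with no non-zero morphisms between them.

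The line bundles are the $\cO(a\fp_1+b\fp_2)$ with $(a,b)\in\Z^2/\Z(m,-m)$. Their degrees are $\lfloor a/m\rfloor+\lfloor b/m\rfloor$. There is a non-zero morphism from $(a,b)$ to $(a',b')$ exactly when $a\leq a'$ and $b\leq b'$ for some representatives. The preimage in $\Z^2$ of one of our sets is thus the graph of a decreasing bijection between two subsets of $\Z$, each a union of $r$ classes modulo $m$. The choice of these classes contributes $e_r(\x)e_r(\y)$.

Enumerate the two subsets increasingly as $(a_i)_{i\in\Z}$ and $(b_i)_{i\in\Z}$, with $a_0$ and $b_0$ the least non-negative elements. The decreasing bijections are $a_i\mapsto b_{c-i}$ with $c\in\Z$. The underlying bundle is then $\bigoplus_{i=0}^{r-1}\cO(\lfloor(c-i)/r\rfloor)$. It has degree $c+1-r$ and $h^0=\max(c+1,0)$, and it is admissible if $c\geq0$. All these objects are defined over $\F_q$. The linear term of $\log Z_3$ is therefore $\zeta_0(u)\sum_{r\geq1}u^{1-r}e_r(\x)e_r(\y)$, and Lemma \ref{l:mac}(iii) applies.
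\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
Write $a_\lambda=a_\lambda(\mathbb P^1)$ and fix a degree $r\leq n$. By \eqref{e:fact} and Lemma \ref{l:P1}, the part of degree $r$ of $\mathcal K$ is $\sum_{|\lambda|=r}a_\lambda\Pi_\lambda\otimes\Pi_\lambda$. By Lemma \ref{l:mac}(ii), it is a non-degenerate tensor on the space of symmetric polynomials of degree $r$. The number of terms in the sum is the dimension of that space. Hence the $\Pi_\lambda$ are symmetric and form a basis of it.

Let $c_\lambda$ be the coefficient of $z$ in $\Pi_\lambda(1,z,0,\dots)$. The last assertion of Lemma \ref{l:P1} gives
\[
\sum_\lambda a_\lambda(\Delta\Pi_\lambda)\otimes\Pi_\lambda=\sum_\lambda a_\lambda c_\lambda\,\Pi_\lambda\otimes\Pi_\lambda .
\]
So $\Pi_\lambda$ is an eigenvector of $\Delta$, and hence a multiple of some $H_\mu$. Lemmas \ref{l:lead} and \ref{l:mac}(i) force $\mu=\lambda$. The identity $Z_1(\x)=Z_2(\x,(1,0,\dots))$ gives $\Pi_\lambda(1,0,\dots)=1$. Thus $\Pi_\lambda=H_\lambda$.

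By Lemma \ref{l:mac}(ii) we now have $a_\lambda=u^{2n(\lambda)}\prod_s\zeta_0(q^au^h)$, and the same holds over every finite extension $\F_Q$ of $\F_q$. So the series $\Gamma(Q,u)=G_\lambda(Q,u)\prod_s(1-Q^au^h)$ satisfy
\[
\prod_{x\in\mathbb P^1_{\F_Q}}\Gamma(Q^{\deg x},u^{\deg x})=1\qquad\text{for all }Q.
\]
If $\Gamma(Q,u)=1+\gamma(Q)u^j+O(u^{j+1})$ for all $Q$, with $j\ge1$, this gives $(Q+1)\gamma(Q)=0$. By induction $\Gamma=1$, that is,
\[
G_\lambda(Q,u)=\prod_{s\in\lambda}(1-Q^au^h)^{-1}.
\]
Substituting in \eqref{e:fact} gives $Z=\Psi$ for every curve $\Sigma$. Applying this over $\F_{q^e}$ gives $\psi_e(\log\Psi)=\sum_jF_{ej}/j$. M\"obius inversion then gives $F_1=\Log\Psi$.
\end{proof}

\section{Hilbert schemes of spectral curves}\label{sec:hilb}

In Sections \ref{sec:hilb} to \ref{sec:GL} we assume $k\geq3$, as Remark \ref{r:k3} allows. Put
\[
\delta=n^2(g-1)+1+k\,\frac{n(n-1)}2 .
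\]

\subsection{Generic residues}\label{s:res}

The following definitions make sense over any field. Let $\fh$ be the space of $\xi=(\xi_1,\dots,\xi_k)\in(\mathbb A^n)^k$ whose entries have total sum zero. Let $\fh^\circ$ be the open subset on which each $\xi_i$ has distinct entries and, for $0<r<n$, no sum of $r$ entries from each $\xi_i$ vanishes. The group $\fS$ acts freely on $\fh^\circ$.

A Higgs bundle is a bundle $E$ of rank $n$ on $\Sigma$ with a map $\varphi:E\to E\otimes K_\Sigma(D)$. Its characteristic polynomial lies in $\cA=\bigoplus_{i=1}^nH^0(K_\Sigma(D)^i)$. Restriction to $D$ gives a map $\cA\to\fh/\fS$. By Riemann--Roch its fibres $\cA_\xi$ are affine spaces of dimension $\delta$. Let $\cA^\circ$ be the preimage of $\fh^\circ/\fS$.

The spectral curve of a point of $\cA^\circ$ is locally planar of arithmetic genus $\delta$. It is reduced, being \'etale over $D$. It is geometrically irreducible, since the residue theorem applied to the trace of a proper factor would contradict the definition of $\fh^\circ$. Higgs bundles with this characteristic polynomial correspond to torsion-free sheaves of rank one on the spectral curve \cite{BNR}. Their automorphisms are scalars.

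Let $\Hilb^d\to\cA^\circ$ be the relative Hilbert scheme of $d$ points of the spectral curves, and let $\Hilb^d_\xi$ be its restriction to $\cA_\xi$.

\subsection{Counting points}

\begin{prop}\label{p:hilb}
Assume that the characteristic is large with respect to $n$. Let $\xi\in\fh^\circ(\overline\F_q)$ satisfy $\mathrm{Frob}(\xi)=\sigma\xi$ with $\sigma\in\fS$, so that $\Hilb^d_\xi$ is defined over $\F_q$. Then
\[
\sum_{d\geq0}|\Hilb^d_\xi(\F_q)|\,u^d=\sgn(\sigma)\,q^\delta u^{\delta-1-n(g-1)}\,\langle\Phi_n(q,\alpha;u),p_\sigma\rangle .
\]
\end{prop}

\begin{proof}
Let $O_i\subset\mathfrak{gl}_n(\F_q)$ be the orbit with eigenvalues $\xi_i$. For $b\in\{0,1\}$, let $Y_b$ be the sum of $q^{b\,h^0(E)}u^{\deg E}$ over the Higgs bundles with $E$ admissible and with residues in $O_1,\dots,O_k$.

On an integral Gorenstein curve, subschemes of length $d$ correspond by duality to torsion-free sheaves of rank one and Euler characteristic $d+1-\delta$, equipped with a non-zero section up to scalars. The corresponding bundle $E$ has degree $d+1-\delta+n(g-1)$. It is admissible, because it contains $\bigoplus_{0\le i<n}K_\Sigma(D)^{-i}$ with finite colength. Therefore
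\[
\frac{Y_1-Y_0}{q-1}=\sum_d|\Hilb^d_\xi(\F_q)|\,u^{d+1-\delta+n(g-1)} .
\]
By Theorem \ref{t:count}, it is enough to prove
\begin{equation}\label{e:Yb}
Y_b=\sgn(\sigma)\,q^\delta\langle I^b_1,p_\sigma\rangle .
\end{equation}

\emph{Step 1: Fourier transform.} Fix a non-trivial additive character $\psi$ of $\F_q$. Consider the exact sequence
\[
0\to\Hom(E,E\otimes K_\Sigma)\to\Hom(E,E\otimes K_\Sigma(D))\to\bigoplus_i\End(E_{p_i})\to(\End E)^* .
\]
Together with Riemann--Roch, it shows that the number of Higgs fields on $E$ with residues in the $O_i$ is
\begin{equation}\label{e:fields}
q^{n^2(g-1)}\sum_{\theta\in\End E}\ \prod_{i=1}^k\ \sum_{X\in O_i}\psi\big(\Tr X\theta(p_i)\big).
\end{equation}

For a matrix $\theta$ over $\F_q$, let $\Fl(\theta)$ be the generating polynomial of the $\theta$-stable $m$-step flags, weighted by their type. It is symmetric, by commutativity of the classical Hall algebra. Hence the $\Theta^b_e$ are symmetric, and so are the $I_e^b$ by Lemma \ref{l:log}. For nilpotent $\theta$, the Green function of type $\rho$ takes the value $\langle\Fl(\theta),p_\rho\rangle$.

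We use the formula of Springer and Kazhdan \cite{Spr,Kaz}; see also \cite[\S2.5]{HLRV}. Choose $X_i\in O_i$ and put $\mathfrak t=\F_q[X_i]$. The formula states that
\[
\sum_{X\in O_i}\psi(\Tr X\theta)=\sgn(\sigma_i)\,q^{n(n-1)/2}\sum_{\gamma\in\mathfrak t,\ \gamma\sim\theta_s}\psi(\Tr X_i\gamma)\,Q_\gamma(\theta_n).
\]
Here $\theta=\theta_s+\theta_n$ is the Jordan decomposition, conjugated so that $\theta_s=\gamma$, and $Q_\gamma$ is the Green function of the centralizer of $\gamma$ attached to $\mathfrak t$.

Let $J=\bigsqcup_iJ_i$ be the set of cycles of $\sigma$. For $j\in J_i$, let $\rho_j$ be its length, let $\xi_{(j)}\in\F_{q^{\rho_j}}$ be one of the corresponding entries of $\xi_i$, and let $\partial_j$ be the derivation adjoint to multiplication by $p_{\rho_j}(\x_i)$. For $B\subset J$ put $\partial_B=\prod_{j\in B}\partial_j$. Let $[\ \cdot\ ]_0$ denote the constant term of a symmetric function. For a monic irreducible polynomial $f$ over $\F_q$, put
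\[
c_j(f)=\frac1{\deg f}\sum_{\gamma\in\F_{q^{\rho_j}},\ f(\gamma)=0}\psi\big(\Tr_{\F_{q^{\rho_j}}/\F_q}(\xi_{(j)}\gamma)\big).
\]
We have $\mathfrak t=\prod_{j\in J_i}\F_{q^{\rho_j}}$. Group its elements by the minimal polynomials $f_j$ of their coordinates. The sum over $\gamma\in\mathfrak t$ becomes
\[
\sum_{(f_j)_{j\in J_i}}\ \prod_{j\in J_i}c_j(f_j)\ \prod_f\big[\partial_{\{j\in J_i\,:\,f_j=f\}}\Fl(\theta_f)\big]_0 ,
\]
where $\theta_f$ is the $f$-primary part of $\theta$. Indeed, if $\deg f=e$, then $\Fl(\theta_f)$ is the flag polynomial of a nilpotent matrix over $\F_{q^e}$ evaluated at $\x^e$. The factors $1/\deg f$ then come from $\langle G(\x^e),p_{e\rho}\rangle=e^{\ell(\rho)}\langle G,p_\rho\rangle$.

\emph{Step 2: summation over bundles.} A bundle with an endomorphism is the direct sum of its primary parts. An $f$-primary one is the same as a bundle with a nilpotent endomorphism over $\F_{q^{\deg f}}$. Summing \eqref{e:fields} over $E$ with weight $q^{b\,h^0(E)}u^{\deg E}/|\Aut E|$, we get
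\[
\frac{Y_b}{q-1}=\sgn(\sigma)\,q^{\delta-1}\,T,\qquad
T=\sum_{(f_j)_{j\in J}}\prod_jc_j(f_j)\prod_f\big[\partial_{\{j\,:\,f_j=f\}}\Theta^b_{\deg f}\big]_0 .
\]
By the formula for the derivatives of an exponential, $T$ is the sum, over the set partitions of $J$, of the products over the blocks $B$ of
\[
T_B=\sum_f\prod_{j\in B}c_j(f)\,\big[\partial_B\log\Theta^b_{\deg f}\big]_0
=\sum_{r\geq1}\frac{[\partial_BI_r^b]_0}{r(q^r-1)}\sum_{\gamma\in\F_{q^r}}\prod_{j\in B}c_j(f_\gamma).
\]
Here $f_\gamma$ is the minimal polynomial of $\gamma$, and the second equality is Lemma \ref{l:log}.

\emph{Step 3: genericity.} The series $I_r^b$ involves only $r$-th powers of the variables, and each of its terms has the same degree in all the $\x_i$. So $[\partial_BI^b_r]_0=0$ unless $r$ divides $\rho_j$ for all $j\in B$ and $n_B=\sum_{j\in B\cap J_i}\rho_j$ is independent of $i$. In that case put $\beta_j=\Tr_{\F_{q^{\rho_j}}/\F_{q^r}}\xi_{(j)}$. Then
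\[
c_j(f_\gamma)=\frac1r\sum_{a=0}^{r-1}\psi\big(\Tr_{\F_{q^r}/\F_q}(\gamma\beta_j^{q^a})\big).
\]
The sum over $\gamma$ therefore vanishes unless $\sum_{j\in B}\beta_j^{q^{a_j}}=0$ for some exponents $a_j$. This is a sum of $n_B/r$ entries from each $\xi_i$. Since $\xi\in\fh^\circ$, we must have $r=1$ and $B=J$, and then the sum over $\gamma$ equals $q$. Hence $T=\frac q{q-1}\langle I_1^b,p_\sigma\rangle$, which is \eqref{e:Yb}.
\end{proof}

\section{The perverse filtration}\label{sec:perv}

We now take $(\Sigma,D)$ over $\C$. Cohomology has rational coefficients, and we use mixed Hodge modules \cite{Sai}.

\subsection{Review of the $P=W$ theorem}\label{s:PW}

Choose parabolic weights $\tau^0\in([0,1)^n)^k$, distinct at each puncture, with integral total sum $-e$, and such that $\eta^0=\exp(-2\pi\sqrt{-1}\,\tau^0)$ is a generic tuple of eigenvalues. Let $\cM_{\eta^0}$ be the corresponding character variety. Let $\cN$ be the moduli space of $\tau^0$-stable Higgs bundles of rank $n$ and degree $e$ with a complete flag at each $p_i$ preserved by the residue.

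We recall the following facts \cite{Yok,LM}, \cite[\S8]{HMMS}. The diagonal parts of the residues give a smooth morphism $\cN\to\fh$, with fibres $\cN_\xi$ of dimension $2\delta$. The Hitchin map $\cN\to\cA\times_{\fh/\fS}\fh$ is projective and equivariant for the scaling of the Higgs field. Over $\fh^\circ$, stability is automatic and the flags are determined by the order of the eigenvalues. So $\fS$ acts on $\cN|_{\fh^\circ}$, and the quotient is a relative compactified Jacobian $h:\mathcal J\to\cA^\circ$ of the spectral curves.

The map $\cN_\xi\to\cA_\xi$ defines the perverse filtration $P_\bullet$ on $H^\bullet(\cN_\xi)$. We normalize it to have graded pieces in degrees $0,\dots,2\delta$.

Let $\mathbb E$ be a universal bundle on $\cN\times\Sigma$, let $\mathbb L_{i,a}$ be the graded pieces of its flags, and put $c=c_1(\mathbb E|_{\cN\times p_1})/n$. The \emph{tautological classes} are the K\"unneth components of $\mathrm{ch}(\mathbb E)\exp(-c)$ and the classes $c_1(\mathbb L_{i,a})-c$. They do not depend on the choice of $\mathbb E$. Let $R$ be the free graded-commutative algebra on symbols for those of positive degree. We let $\fS$ act on $R$ by permuting the symbols $c_1(\mathbb L_{i,a})-c$ and fixing the others.

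\begin{theorem}\label{t:PW}
\begin{enumerate}
\item[(i)] {\rm\cite{LL}} The map $R\to H^\bullet(\cN_0)$ is surjective.
\item[(ii)] {\rm\cite[\S8]{HMMS}, see also \cite[Theorem A]{Su}} The non-abelian Hodge homeomorphism $\cN_0\cong\cM_{\eta^0}$ identifies $P_iH^\bullet(\cN_0)$ with $W_{2i}H^\bullet(\cM_{\eta^0})$.
\end{enumerate}
\end{theorem}

The non-abelian Hodge correspondence \cite{Sim,Kon} does not change the underlying smooth bundle with its flags. It therefore takes the tautological classes to those of the Deligne extension with exponents $\tau^0$, equipped with the eigenlines of its residues.

The next lemma is a variant of \cite[Propositions 8.6 and 8.9]{HMMS} and of \cite{dCM}.

\begin{lemma}\label{l:def}
For $\xi\in\fh^\circ$, the cohomology of $\cN_\xi$ is pure. There is an isomorphism $H^\bullet(\cN_\xi)\cong H^\bullet(\cN_0)$ which respects the perverse filtrations and the maps from $R$.
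\end{lemma}

\begin{proof}
The restriction $\cN'$ of $\cN$ to the line $\C\xi$ is semiprojective and smooth over that line. By \cite[Corollary 1.3.3]{HRV2} and its proof, the cohomology of $\cN'$ is pure and restricts isomorphically to every fibre.

Decompose the direct image of $\Q_{\cN'}$ under the Hitchin map into shifted perverse sheaves. By smoothness and properness, each summand has no vanishing cycles along any fibre of the projection to $\C\xi$. Its restriction to a fibre is then its complex of nearby cycles, and so is perverse after a shift by $[-1]$. Thus one decomposition splits the perverse filtrations of $\cN'$ and of all its fibres. The restriction isomorphisms are direct sums over this decomposition, so they are filtered isomorphisms.
\end{proof}

Let $\overline R=H^\bullet(\cN_0)$, viewed as a filtered quotient of $R$. By the lemma, it is the same filtered quotient as $H^\bullet(\cN_\xi)$, for every $\xi\in\fh^\circ$. The isomorphisms $\cN_\xi\cong\cN_{\sigma\xi}$ then show that the action of $\fS$ descends to $\overline R$ and preserves $P_\bullet$. Define the $\fS$-modules
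\[
V^{i,j}=\big(\Gr^P_{2\delta-i}\overline R^{\,4\delta-j}\big)^* .
\]

\subsection{The equivariant perverse polynomial}

\begin{theorem}\label{t:perv}
For every $\sigma\in\fS$,
\[
\sum_{i,j}\Tr(\sigma\mid V^{i,j})\,u^i(-v)^j=(v^2u)^\delta\,\Big\langle\HH_n\Big(v\sqrt u,\frac1{\sqrt u}\Big),\varepsilon p_\sigma\Big\rangle .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: Hilbert schemes.} The variety $\mathcal J$ is smooth. For large $d$, the variety $\Hilb^d$ is, \'etale locally on $\cA^\circ$, a projective bundle over $\mathcal J$, so it is smooth. Adding disjoint smooth points to a subscheme shows that $\Hilb^d$ is smooth for all $d$. The case $d=1$ shows that the general spectral curve is smooth.

Let $K_i$ be the intersection complex on $\cA^\circ$, placed generically in degree zero, which extends the $i$-th exterior power of the first cohomology of the smooth spectral curves. The theorem of \cite{MY,MiS} applies to families of integral locally planar curves whose relative Hilbert schemes are smooth. Writing $h_d:\Hilb^d\to\cA^\circ$, it gives
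\begin{equation}\label{e:MY}
Rh_*\Q\cong\bigoplus_{i=0}^{2\delta}K_i[-i],\qquad Rh_{d*}\Q\cong\bigoplus_{i,b\geq0,\ i+b\leq d}K_i(-b)[-i-2b].
\end{equation}
These are isomorphisms of Hodge modules, since all summands have full support and they hold over the locus of smooth curves.

Take direct images with compact support to $\fh^\circ/\fS$, and pull back to a sufficiently small $\fS$-stable dense open subset $\fh'\subset\fh^\circ$. By Lemma \ref{l:def}, the tautological classes trivialize the local system $H^\bullet(\cN_\xi)$ on $\fh'$ equivariantly, with fibre $\overline R$. By Poincar\'e duality, the summand $H_c^{j-i}(\cA_\xi,K_i)$ of $H_c^j(\cN_\xi)$ forms a constant local system, pure of weight $j$, whose module of global sections is $V^{i,j}$.

By \eqref{e:MY}, the groups $H^j_c(\Hilb^d_\xi)$ also form a constant local system on $\fh'$, pure of weight $j$. Its $\fS$-module of global sections $U^j_d$ satisfies
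\begin{equation}\label{e:UV}
\sum_{d,j}\Tr(\sigma\mid U^j_d)\,u^d(-v)^j=\frac{\sum_{i,j}\Tr(\sigma\mid V^{i,j})\,u^i(-v)^j}{(1-u)(1-v^2u)} .
\end{equation}

\emph{Step 2: reduction to a finite field.} Fix $d$, and spread out $\Sigma$, $D$ and $\fh'$ over a finitely generated subring of $\C$. After localizing this ring, the $\ell$-adic sheaves formed by the $H^j_c(\Hilb^d_\xi)$ on $\fh'$ are pulled back from lisse sheaves with $\fS$-action on the base. After a further localization these are pure of weight $j$, by the comparison of Hodge and Frobenius weights \cite[\S14]{Del} applied to one fibre.

Choose a closed point with residue field $\F_q$ of large characteristic. We get an operator $\mathrm{Fr}$ on $U^j_d\otimes\Q_\ell$ which commutes with $\fS$ and has eigenvalues of absolute value $q^{j/2}$. The $\sigma$-twisted form of $\fh'$ is a dense open subset of a vector space, and its complement has bounded degree. As $q$ is large, it has points over $\F_{q^r}$ for every $r\geq1$, where we twist the $q^r$-Frobenius by $\sigma$.

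Let $\phi(q,\alpha)\in\Q[q,\alpha]$ be the coefficient of $u^d$ on the right-hand side of Proposition \ref{p:hilb}. It is the same for $\sigma$ and $\sigma^{-1}$. That proposition and the trace formula give
\[
\sum_j(-1)^j\Tr(\sigma\,\mathrm{Fr}^r\mid U^j_d)=\phi(q^r,\alpha_1^r,\dots,\alpha_{2g}^r)\qquad(r\geq1).
\]
Both sides are linear combinations of the linearly independent sequences $(\gamma^r)_{r\geq1}$. Replace such a sequence by $v^j$ when $|\gamma|=q^{j/2}$. Since $|\alpha_i|=q^{1/2}$, we get
\[
\sum_j\Tr(\sigma\mid U^j_d)(-v)^j=\phi(v^2,v,\dots,v).
\]
By Lemma \ref{l:spec}, the left-hand side of \eqref{e:UV} is therefore
\[
\frac{\sgn(\sigma)\,(v^2u)^\delta}{(1-u)(1-v^2u)}\Big\langle\HH_n\Big(v\sqrt u,\frac1{\sqrt u}\Big),p_\sigma\Big\rangle .
\]
Comparing with the right-hand side of \eqref{e:UV} proves the theorem.
\end{proof}

\section{$\GL_n$-character varieties}\label{sec:GL}

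\subsection{Varying the eigenvalues}

Let $B=TU\subset\GL_n$ be the upper triangular Borel subgroup. Let $\T$ be the set of generic tuples $\eta\in T^k$, with repeated eigenvalues allowed. It is a dense open subset of the torus $\{\prod_i\det\eta_i=1\}$. Let $\cX$ be the quotient by $\PGL_n$ of the variety of all solutions of $\prod_j[A_j,B_j]\prod_iX_i=1$ with generic eigenvalues. These solutions are irreducible, so the action is free. Let $\widetilde\cX$ parametrize in addition a complete $X_i$-stable flag for each $i$. We have maps
\[
\pi:\widetilde\cX\longrightarrow\cX'=\cX\times_{\T/\fS}\T\longrightarrow\T .
\]

The morphism from $\cX$ to the stack $[\{(X_i)\in\GL_n^k\mid\prod_i\det X_i=1\}/\PGL_n^k]$ is smooth. Indeed, for a local system $\mathcal L$, the restriction from $H^1(\Sigma\setminus D,\End\mathcal L)$ to the first cohomology of the boundary circles has cokernel $H^2_c(\Sigma\setminus D,\End\mathcal L)$. This is one-dimensional by irreducibility, and it accounts for the determinant condition.

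Thus $\widetilde\cX\to\cX'$ is obtained by smooth base change from a product of Grothendieck--Springer resolutions, subject to the determinant condition. In particular $\pi$ is smooth of relative dimension $2\delta$, and the direct image of $\Q_{\widetilde\cX}$ on $\cX'$ is $\IC_{\cX'}$.

Let $\mathbf Y=\{y\in(\C^\times)^k\mid\prod_iy_i=1\}$ act by $X_i\mapsto y_iX_i$. The group $\fS\times\mathbf Y$ acts compatibly on $\cX'$ and $\T$. Hence $R\pi_!\Q$ is $\fS\times\mathbf Y$-equivariant.

\begin{prop}\label{p:tate}
Each $R^j\pi_!\Q$ is a variation of mixed Hodge structure on $\T$ whose weight-graded pieces are direct sums of constant Tate variations.
\end{prop}

\begin{proof}
We adapt the stratification of \cite{MelCell} to the whole family. Call a variety $f:Y\to\T$ \emph{good} if all $R^jf_!\Q$ have the stated property. Complexes with this property are stable under cones and direct summands, because polarizable pure variations are semisimple. So a variety filtered by good strata is good, and so is the base of an affine space bundle with good total space.

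The base $Y$ of a good $\Gm$-bundle is also good. Indeed, the cone of the Euler class acting on $Rf_!\Q$ has the property, hence so has the cone of each of its powers. A large power is zero, and its cone contains $Rf_!\Q$ as a summand.

\emph{Step 1: reduction to a word.} Making the last flag standard gives a principal $B/\Gm$-bundle over $\widetilde\cX$. It is enough to show that its total space is good. This space parametrizes $\eta\in\T$, matrices $A_j,B_j$, and for $i<k$ a matrix $X_i$ with a stable flag on which it has diagonal $\eta_i$, such that
\[
\prod_j[A_j,B_j]\,X_1\cdots X_{k-1}\,\eta_k\in U .
\]
Stratify it by the Bruhat cells of the $A_j$, the $B_j$ and the flags. After passing to an affine space bundle over a stratum, we can write
\[
X_i=v\,w_i\eta_i\,u\,w_i^{-1}v^{-1},\qquad A_j=u_1n_ju_1',\qquad B_j=u_2n_j'u_2' .
\]
Here all the $u$'s and $v$'s are free variables in $U$, the $w_i$ are fixed permutation matrices, and $n_j,n'_j$ run over the monomial matrices with given permutations. We have
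\[
[A_j,B_j]=u_1\,n_j\,(u_1'u_2)\,n_j'\,(u_2'u_1'^{-1})\,n_j^{-1}\,(u_1^{-1}u_2'^{-1})\,n_j'^{-1}\,u_2^{-1},
\]
and the first four unipotent factors are coordinates on $U^4$. Absorb the last unipotent factor of each block in the first one of the next block, and the very last one in $U$. The equation becomes $v_1m_1\cdots v_rm_r\eta_k\in U$, with free $v_l\in U$ and monomial $m_l$. Moreover
\[
m_1\cdots m_r\eta_k=\mathbf m:=\prod_j[n_j,n_j']\prod_{i=1}^kw_i\eta_iw_i^{-1}\qquad(w_k=1).
\]
Let $b_a(z)$ be the matrix $\left(\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right)$ in positions $a,a+1$. Using a reduced word for $m_l$, write $v_lm_l$ as a product of matrices $b_a(z)$ with free parameters, a diagonal matrix, and an element of $U$, which we again absorb to the right. Up to an affine space factor, the equation now says that a word in matrices $b_a(z)$ and diagonal matrices lies in $U$. Setting every $z$ to zero turns this word into $\mathbf m$.

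\emph{Step 2: stratification of the word.} Read the word from the left, writing each partial product as $u\,n\,u'$ with $u,u'\in U$ and $n$ monomial. A diagonal letter multiplies $n$ on the right. For a letter $b_a(z)$, we have $u'b_a(z)\in b_a(z')U$, where $z'-z$ is a regular function of the earlier variables. We take $z'$ as a new coordinate.

If $n$ sends the $a$-th simple root to a positive root, then $n$ is replaced by $n\,b_a(0)$ and $z'$ stays free. Otherwise we separate two strata. On $z'=0$, again $n$ is replaced by $n\,b_a(0)$. On $z'\neq0$ we use
\[
b_a(z')=\begin{pmatrix}1&0\\1/z'&1\end{pmatrix}\begin{pmatrix}z'&0\\0&-1/z'\end{pmatrix}\begin{pmatrix}1&1/z'\\0&1\end{pmatrix}.
\]
It shows that $n$ is replaced by $r(c)\,n\,b_a(0)$. Here $r(c)$ is the matrix $\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$ in a fixed pair of positions, and $c\in\Gm$ can replace $z'$ as a coordinate.

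The word lies in $U$ exactly when the final $n$ is $1$. So each stratum is the product of an affine space and of the variety of $(c_l,n_j,n_j',\eta)$ satisfying
\begin{equation}\label{e:mono}
r_s(c_s)\cdots r_1(c_1)\,\mathbf m=1 .
\end{equation}

\emph{Step 3: the monomial equation.} Suppose that \eqref{e:mono} has a solution. Let $\Gamma\subset S_n$ be generated by the permutations underlying the $r_l$, $n_j$ and $n_j'$. Take determinants in \eqref{e:mono} on the coordinate subspace of a $\Gamma$-orbit. The $r_l$ and the commutators contribute $1$. Since $\eta$ is generic, $\Gamma$ is transitive.

Move the torus variables to the left. The equation becomes $\phi(x)=\mu(\eta)$, where $\phi:\Gm^s\times T^{2g}\to T\cap\SL_n$ is a homomorphism and $\mu:\T\to T\cap\SL_n$ is a morphism. We claim that $\phi$ is surjective on cocharacters.

Let $\ell$ be the projection from $\Z^n$ to its quotient by the image of the cocharacters, and go through \eqref{e:mono} from the left. The variables $c_s,\dots,c_1$ show in turn that $\ell$ is invariant under the transpositions of $r_s,\dots,r_1$. Next consider a commutator with permutations $w,w'$, and suppose that $\ell$ is invariant under all earlier permutations. Its two torus variables give
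\[
\ell\circ(1-ww'w^{-1})=0,\qquad\ell\circ(w-ww'w^{-1}w'^{-1})=0 .
\]
So $\ell$ is invariant under $ww'w^{-1}$ and $ww'$, hence under $w$ and $w'$. Thus $\ell$ is $\Gamma$-invariant. By transitivity it kills all vectors of sum zero, which proves the claim.

It follows that $\phi$ has a section and that its kernel is a torus. Each non-empty stratum is therefore isomorphic over $\T$ to $\mathbb A^a\times\Gm^b\times\T$ for some $a,b$, and is good.
\end{proof}

\begin{prop}\label{p:V}
The space of global sections of the constant sheaf $\Gr^W_{2i}R^j\pi_!\Q$ is isomorphic to $V^{i,j}$ as an $\fS$-module, and $\mathbf Y$ acts trivially on it.
\end{prop}

\begin{proof}
The second assertion holds because $\mathbf Y$ is connected. By Proposition \ref{p:tate} and duality, $R^\bullet\pi_*\Q$ is a local system whose stalks are the cohomology groups of the fibres.

Let $\widetilde\T$ be the set of $\tau\in(\C^n)^k$ with total sum $-e$ such that $\exp(-2\pi\sqrt{-1}\,\tau)$ is generic and regular semisimple. It is the complement of a locally finite family of complex hyperplanes in an affine space, so it is connected. It is $\fS$-stable and contains $\tau^0$. The Deligne extensions with exponents $\tau$, with their eigenlines, define tautological classes on $\widetilde\cX\times_\T\widetilde\T$. Permuting the exponents leaves the extension unchanged and permutes the eigenlines.

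We thus get an $\fS$-equivariant morphism from the constant sheaf $R$ to the pullback of $R^\bullet\pi_*\Q$ to $\widetilde\T$. By \S\ref{s:PW}, at $\tau^0$ it identifies the target with $\overline R$, and $W_{2i}$ with $P_i$. By connectedness it does so everywhere. Now take graded pieces and apply Poincar\'e duality in dimension $2\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}\label{s:proofA}

Let $\eta\in\T$ list the eigenvalues of $\bC$, and let $\fS_\eta$ be its stabilizer. Let $\lambda^{i,c}$ be the Jordan type of $C_i$ at the eigenvalue $c$. Let $S_\bC=\bigotimes_{i,c}S^{\lambda^{i,c}}$ be the corresponding irreducible $\fS_\eta$-module, with the convention that a one-row partition gives the trivial module. Put
\[
b_\bC=\sum_{i,c}n(\lambda^{i,c})=\delta-d_\bC/2 .
\]
Springer theory \cite{BM} and smooth base change give a canonical $\fS_\eta$-equivariant decomposition of mixed Hodge structures
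\begin{equation}\label{e:spr}
H^j_c(\pi^{-1}(\eta))=\bigoplus_{\bC'}S_{\bC'}\otimes IH_c^{j-2b_{\bC'}}(\cM_{\overline{\bC'}})(-b_{\bC'}).
\end{equation}
The sum is over the tuples $\bC'$ with eigenvalues $\eta$, and $S_{\bC'}$ appears as the top cohomology of a product of Springer fibres. With Proposition \ref{p:tate}, this proves the Hodge--Tate assertion.

Let $y\in H(\bC)$. Let $\sigma\in\fS$ be the permutation with $\sigma(y\eta)=\eta$ which is increasing on each set of indices carrying the same eigenvalue. The element $(\sigma,y)$ fixes $\eta$, so it acts on \eqref{e:spr}. We describe this action.

When the eigenvalues of $X_i$ are close to $y_i\eta_i$, the space $\C^n$ splits according to the clusters of eigenvalues. A stable flag with diagonal close to $y_i\eta_i$ is then the same as a stable flag in each summand. The same holds near $\sigma_i(y_i\eta_i)$. Keeping the flags in the summands defines an isomorphism between the preimages under $\pi$ of neighbourhoods of $y\eta$ and of $\eta$. It covers the action of $\sigma$ on $\cX'$, so it induces the equivariant structure of $\IC_{\cX'}$.

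Hence $(\sigma,y)$ acts on $\pi^{-1}(\eta)$ by multiplying $X_i$ by $y_i$ and keeping the flags in the generalized eigenspaces. On the summand $\bC'=\bC$ of \eqref{e:spr}, it acts by $y$ on intersection cohomology and by permuting the tensor factors of $S_\bC$. We also write $\sigma$ for this permutation of factors. Proposition \ref{p:V} and Schur's lemma give
\[
\Tr\Big(y\ \Big|\ \Gr^W_{2i-2b_\bC}IH_c^{j-2b_\bC}(\cM_{\overline\bC})\Big)=\frac1{|\fS_\eta|}\sum_{w\in\fS_\eta}\Tr(w\sigma\mid S_\bC)\,\Tr(w\sigma\mid V^{i,j}).
\]

Suppose that $\sigma$ cyclically permutes $r$ blocks of type $\lambda$, and let $\overline w$ be the product of the components of $w$ along this cycle. On these blocks, $w\sigma$ has trace $\chi^\lambda(\overline w)$ and power sum $\psi_r(p_{\overline w})$. Averaging gives $\psi_r(s_\lambda)$, and so
\[
\frac1{|\fS_\eta|}\sum_{w\in\fS_\eta}\Tr(w\sigma\mid S_\bC)\,p_{w\sigma}=s_{\bC,y}.
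\]
Now apply Theorem \ref{t:perv} with $u=q$ and $v=-t$. We obtain
\[
(qt^2)^{b_\bC}\,IH^y_c(\cM_{\overline\bC};q,t)=(qt^2)^\delta\Big\langle\HH_n\Big(-t\sqrt q,\frac1{\sqrt q}\Big),\varepsilon s_{\bC,y}\Big\rangle ,
\]
which is the formula of Theorem \ref{thmA}.\qed

\section{$\PGL_n$-character stacks}\label{sec:PGL}

\subsection{Proof of Theorem \ref{thmB}}\label{s:proofB}

We follow the reduction of \cite[\S5]{LS}. Let $M$ be the quotient by $\PGL_n$ of the variety of tuples in $\GL_n^{2g}\times\prod_i\overline C_i$ for which $\prod_j[A_j,B_j]\prod_iX_i$ is a scalar $\nu$. Then $M=\bigsqcup_\nu\cM_{\overline{\bC(\nu)}}$. The groups $A(\bcC)$ and $\Gm^{2g}$ act on $M$ by scaling the matrices.

The morphism $[M/\Gm^{2g}]\to\cM_{\overline\bcC}$ is obtained by base change from $\prod_i\overline C_i\to\prod_i\overline\cC_i$. It is therefore finite and surjective, and it is an $A(\bcC)$-torsor over $\cM_\bcC$. The preimage of $\cM_\bcC$ is smooth and dense \cite[Theorems 3.5 and 3.8]{L}. Finite direct images commute with intermediate extension, so
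\[
IH^\bullet_c([M/\Gm^{2g}])\otimes\C=\bigoplus_\chi IH^\bullet_c(\cM_{\overline\bcC},\cE_\chi)
\]
is the isotypic decomposition under $A(\bcC)$.

Let $M^1\subset M$ be defined by $\det A_j=\det B_j=1$. Then $M=(M^1\times\Gm^{2g})/\mu_n^{2g}$ and $[M/\Gm^{2g}]=[M^1/\mu_n^{2g}]$. Since $\mu_n^{2g}$ acts trivially on the cohomology of $\Gm^{2g}$, we get an $A(\bcC)$-equivariant isomorphism
\[
IH_c^\bullet(M)\cong IH_c^\bullet([M/\Gm^{2g}])\otimes H_c^\bullet(\Gm^{2g}).
\]
The last factor has mixed Poincar\'e polynomial $(qt^2+t)^{2g}$.

An element $y\in A(\bcC)$ multiplies $\nu$ by $y_1\cdots y_k$. Its trace on $IH_c^\bullet(M)$ is thus zero unless $y\in H(\bC)$. In that case each of the $n$ pieces contributes the expression of Theorem \ref{thmA}. This expression is unchanged by $y\mapsto y^{-1}$, so orthogonality of characters gives Theorem \ref{thmB}.\qed

\subsection{Proof of Corollary \ref{corC}}

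In Theorem \ref{thmA}, a monomial $z^aw^b$ of $\HH_{\bC,y}$ contributes in degree $j=d_\bC+a$ and weight $j-b$. The weights of $IH^j_c$ are at most $j$. So $b\geq0$, and the pure part is
\[
q^{d_\bC/2}\,\HH_{\bC,y}(-\sqrt q,0)=q^{d_\bC/2}\,\HH_{\bC,y}(0,\sqrt q).
\]
Both formulas now follow from Theorems \ref{thmA} and \ref{thmB}.\qed

\subsection{Positive characteristic}\label{s:charp}

The conjectures of \cite{LS} are also formulated over the algebraic closure of a finite field $\F$, with Frobenius weights.

\begin{prop}
Theorem \ref{thmA} holds, as an identity of polynomials, for generic classes with eigenvalues in $\F$. So does Theorem \ref{thmB} under the assumptions of \cite[\S5.5]{LS}, namely that moreover $n$ divides $|\F|-1$ and $\prod_i\det C_i$ is an $n$-th power in $\F$.
\end{prop}

\begin{proof}
The map $\pi$ and the constructions in the proof of Proposition \ref{p:tate} are defined over $\Z$. That proof shows that $R^j\pi_!\Q_\ell$ is lisse on $\T_{\Z[1/\ell]}$, with composition factors of the form $\Q_\ell(-i)$. This scheme is normal and connected, so the weight filtration and the $\fS$-equivariant structure extend to it from characteristic zero. In each characteristic the extended structure is the one given by Springer theory, since the two agree on the regular semisimple locus.

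The piece $\Gr^W_{2i}$ has composition factors $\Q_\ell(-i)$ only, and it is geometrically constant in characteristic zero. As $\T_{\Z[1/\ell]}\to\Spec\Z[1/\ell]$ is smooth with non-empty geometrically connected fibres, this piece is pulled back from $\Spec\Z[1/\ell]$. Hence Proposition \ref{p:V} holds over $\overline\F$. The arguments of \S\ref{s:proofA} and \S\ref{s:proofB} then apply, with \'etale neighbourhoods in place of analytic ones.
\end{proof}

\section{An example with $n=2$}\label{sec:ex}

Take $g=0$, $n=2$ and $k=5$, with regular semisimple classes. Then $d_\bC=4$. Put $f_1=z^2+w^2$ and $f_2=z^4+z^2w^2+w^4$. By the formulas of \cite[\S9.1]{LS}, the function $\HH_{\bC,y}$ equals
\[
f_2+5f_1+11,\qquad f_2+f_1-1,\qquad f_2-3f_1+3
\]
when $y$ has respectively $0$, $2$ or $4$ coordinates equal to $-1$.

Let $\cC_1,\dots,\cC_4$ be the class of $\mathrm{diag}(1,-1)$ in $\PGL_2$, and let $\cC_5$ be general. Then $A(\bcC)=\mu_2^4$. For $I\subset\{1,2,3,4\}$ put $\chi_I(y)=\prod_{i\in I}y_i$. Theorem \ref{thmB} gives
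\[
H_c(\cM_\bcC,\cE_{\chi_I};q,t)=
\begin{cases}
q^4t^8+(q^3+q^2)t^6+(q^2+q+1)t^4&\text{if }|I|=0\text{ or }4,\\
q^3t^6+(q^2+q)t^4&\text{if }|I|=1\text{ or }3,\\
2q^2t^4&\text{if }|I|=2.
\end{cases}
\]

\end{document}
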